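\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\trivlist\item[]\textit{Proof.\/}}{\hspace*{\fill}$\Box$\endtrivlist}
\newenvironment{proof*}[1]{\trivlist\item[]\textit{#1\/}}{\hspace*{\fill}$\Box$\endtrivlist}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}
\title{An undefinability theorem for first order logic\\ on finite models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper is about the gap between invariance and definability on finite structures. Butz and Moerdijk~\cite{BM} associate with a theory the space of its enumerated models. They show that a continuous predicate on this space which is unaffected by permuting the enumeration is given by a first order formula. A classical relative follows from Craig interpolation: if a sentence mentions a linear order, but its truth does not depend on the choice of that order in any structure, finite or infinite, then the order can be eliminated.

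A structure handed to an algorithm is finite and comes with an enumeration. Here Gurevich showed that first order logic cannot eliminate the order (see \cite[Chapter~5]{Libkin}). One therefore looks for a stronger language, with no access to an enumeration, in which the invariant properties can be defined. For properties decidable in polynomial time this is the problem of a logic for polynomial time~\cite{Gurevich}. The main candidates have been fixed point logic with counting, its extensions by rank and other linear algebraic operators \cite{DGHL,DGP}, and Choiceless Polynomial Time with counting \cite{BGS99,BGS02}.

Our theorem says that all of these fail already at the first order level, even when they are combined. We construct a first order sentence whose truth in a finite structure is independent of the order, but which cannot be evaluated in Choiceless Polynomial Time with counting and arbitrary linear algebraic operators over all prime fields. We also show that no bound $2^{O((\log N)^d)}$ on choiceless time suffices for all order invariant sentences.

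The candidates have been separated from polynomial time one at a time: fixed point logic with counting in~\cite{CFI}, rank logic in~\cite{Lichter}, and linear algebraic logic in~\cite{DGL}. Choiceless Polynomial Time was separated only recently~\cite{OpenAI}, by a linear consistency problem over~$\F_3$. Our theorem implies these four separations, and it moves the separating property down to order invariant first order logic, hence into uniform $\mathrm{AC}^0$. The obvious way to make a problem first order is to pad it with tables, as in Gurevich's example. But padding is just what choiceless algorithms exploit~\cite{BGS02}, so we need a lower bound which survives it.

The proof is self-contained, but several of its ideas are known. Twisted graphs come from~\cite{CFI}, supports from~\cite{BGS99}, and their use in the presence of counting from~\cite{DRR}. The coprime case of the linear algebra goes back to \cite{GP,DGP}, and spreading a twist modulo a high power of~$2$ is Lichter's idea~\cite{Lichter}. We obtain the spreading by gluing over a perfect ring, a device familiar from algebraic geometry (see e.g.~\cite{BS}). We know \cite{OpenAI} only through its abstract. Its method may overlap with our support argument, for which we claim no priority.

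\section{Preliminary definitions}
\label{prelim}

We recall choiceless computation in the form given by Rossman~\cite{Rossman}, which for polynomial time is equivalent to that of \cite{BGS99,BGS02}. Readers who know it need only look at Definition~\ref{operator} and Lemma~\ref{active}.

Signatures are finite and relational. Let $\A$ be a finite structure with $N$ elements, called {\em atoms}. An {\em object\/} is an atom or a finite set of objects. Atoms have no elements. A set is {\em pure\/} if its transitive closure contains no atom; natural numbers are the finite von Neumann ordinals. Permutations of the atoms act on objects.

{\em Terms\/} and {\em formulas\/} are built simultaneously. Variables, $\emptyset$ and $\mathrm{Atoms}$ are terms. Further terms are formed by the operations
\begin{itemize}
\item $\mathrm{Pair}(x,y)=\{x,y\}$ and $\mathrm{Union}(x)=\bigcup x$;
\item $\mathrm{Unique}(x)$, which is $y$ if $x=\{y\}$ and $\emptyset$ otherwise;
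\item $\mathrm{Card}(x)$, the number of elements of $x$;
\item comprehension $\{t_1(y)\mid y\in t_2,\ \varphi(y)\}$, for terms $t_1,t_2$ and a formula $\varphi$.
\end{itemize}
Formulas are Boolean combinations of equations between terms and of relations of $\A$ applied to terms. These relations hold of atoms only.

\begin{definition}\label{operator}
A {\em linear algebraic operator\/} assigns to a prime $p$, a finite set $\Omega$ and a finite list of $\Omega\times\Omega$ matrices over $\F_p$ a natural number $\leq|\Omega|$. This number must not change when all the matrices are conjugated by one linear isomorphism $\F_p^{\Omega}\to\F_p^{\Omega'}$.
\end{definition}

No computability is assumed. Each operator gives a further way of forming a term, from three terms and a formula $\varphi(i,y,z)$. If the terms evaluate to a prime~$p$, a natural number~$l$ and a set~$\Omega$, the operator is applied to the matrices $M_0,\dots,M_{l-1}$, where $M_i(y,z)$ is $1$ if $\varphi(i,y,z)$ holds and $0$ if not. Otherwise the value is~$\emptyset$. For example, the rank of $\sum_i iM_i$ is such an operator, and the prime may depend on the input.

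A {\em program\/} consists of a term $\mathrm{step}(x)$ and formulas $\mathrm{halt}(x)$ and $\mathrm{accept}(x)$. Its {\em run\/} on $\A$ is the sequence $x_0=\emptyset$, $x_{i+1}=\mathrm{step}(x_i)$, up to the first $x_L$ which satisfies $\mathrm{halt}$. The output is the truth value of $\mathrm{accept}(x_L)$. The {\em cost\/} of the run is $N+L$ plus the size of the transitive closure of $\{x_0,\dots,x_L\}$. Choiceless Polynomial Time with counting consists of the classes decided at polynomial cost by programs without operators. Programs of polynomial cost with operators also evaluate the fixed point logics mentioned above, by coding tuples as sets.

During a run, each subexpression of the program is evaluated under certain assignments to the variables: $x$ runs through the $x_i$, and each bound variable runs through the set over which it ranges. We say that these assignments {\em occur}. An object is {\em active\/} if it is an atom, or lies in the transitive closure of the set of all values of terms and variables under assignments which occur.

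\begin{lemma}\label{active}
The set of active objects is invariant under all automorphisms of~$\A$. Its size is bounded by a polynomial in the cost, depending only on the program.
\end{lemma}

\begin{proof}
Evaluation commutes with automorphisms. So these fix each $x_i$ and permute the assignments which occur. By induction on a fixed expression, its evaluation involves a number of objects polynomial in $N$ and in the size of the transitive closure of its arguments. Now sum over the run.
\end{proof}

\section{Invariant sentences and statement of the theorem}

Let $\theta$ be a first order sentence in a signature enlarged by a symbol~$<$. It is {\em order invariant\/} if, for every finite structure $\A$, the truth value of $\theta$ in $(\A,<)$ is the same for all linear orders $<$ of~$\A$. It then defines a class of unordered finite structures.

In the setting of~\cite{BM}, an enumeration of a model orders its elements by first occurrence. So such a sentence is a first order condition on enumerated finite models which is invariant under all permutations of the enumeration.

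\begin{theorem}\label{main}
There are order invariant first order sentences $\theta_1,\theta_2,\dots$ with the following properties.
\begin{enumerate}
\item No program of polynomial cost decides the class defined by $\theta_1$, whatever linear algebraic operators it uses.
\item For each $d\geq1$, no program without operators, of cost $2^{O((\log N)^d)}$, decides the class defined by $\theta_{3d}$.
\end{enumerate}
\end{theorem}

The sentences use the order only to choose elements of non-empty definable sets. The theorem therefore holds also for the choice invariant logic studied by Otto~\cite{Otto}. We describe the sentences and the models in \S\ref{construction}, and prove the lower bounds in~\S\ref{proof}.

\section{Construction of the sentences and the models}
\label{construction}

Fix $k\geq1$. A {\em $k$--system\/} is a finite structure with unary predicates for faces, edges, values, numbers, tables, and nodes of levels $0,\dots,k$. These predicates partition the structure, and nodes of level $0$ are called {\em vertices}. There are further relations expressing the notions below, subject to the axioms (S1)--(S6).
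\begin{itemize}
\item[(S1)] A face is incident with at most four edges. An edge is incident with at most four faces and at most two vertices. A vertex is incident with at least one and at most six edges.
\item[(S2)] Each value belongs to exactly one face or edge, and each face has a value. Each value of an edge $e$ {\em lies over\/} exactly one value of each face incident with~$e$. For every choice of values for these faces, some value of $e$ lies over it.
\item[(S3)] The numbers form an abelian group, with addition given by a ternary relation.
\end{itemize}
A {\em state\/} chooses a value for each face, and for each edge a value lying over the chosen values of its faces. A {\em local state\/} on a set $W$ of vertices makes such choices only for the edges incident with $W$ and for their faces.
\begin{itemize}
\item[(S4)] Every local state on $\{v\}$ determines a number, the {\em output\/} of $v$, through an $8$--ary relation $\Out$. Namely, whenever $y_1,\dots,y_6$ lists the chosen values of the edges at~$v$, with repetitions allowed, the output is the unique $c$ with $\Out(v,y_1,\dots,y_6,c)$.
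\item[(S5)] Let $|W|\leq8$. Suppose that two local states on $W$ give different values to at most four edges, and that all vertices incident with those edges lie in~$W$. Then the two local states have the same sum of outputs over~$W$.
\item[(S6)] There is one node of level $k$, the root. Every other node has exactly one parent, on the next level. Each table belongs to one node $u$ of positive level, assigns a number to each child of $u$, and has a number as its {\em total}. Every such $u$ has a table with all entries zero, and all tables of this kind have total zero. Changing one entry of a table of $u$ in any way gives the entries of some table of~$u$. If two tables of $u$ differ in at most one entry, their totals differ by the same amount as that entry.
\end{itemize}
These axioms are first order, since (S4) and (S5) involve boundedly many elements. By (S6) and finiteness, every function from the children of $u$ to the numbers is given by a table, and the total of any table is the sum of its entries.

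\begin{lemma}\label{sum}
In a $k$--system, the sum of the outputs of all vertices is the same in every state.
\end{lemma}

\begin{proof}
We can pass from one state to another as follows. First change the faces one at a time, each time choosing new values for the edges of that face by~(S2). Then change the edges one at a time. Each step changes at most four edges. Apply (S5) to the set of vertices incident with them; the other vertices keep their outputs.
\end{proof}

\begin{proposition}\label{sentence}
There is an order invariant first order sentence $\theta_k$ which defines the class of $k$--systems in which this sum is zero.
\end{proposition}

\begin{proof}
An order gives a first order definable state: choose the least value of each face, and then the least value of each edge lying over those. Let $\sigma_0(v,c)$ say that the output of $v$ in this state is~$c$. Let $\sigma_{i+1}(u,c)$ say that $u$ has a table with total $c$ whose entry $c'$ at each child $w$ satisfies $\sigma_i(w,c')$. By induction, $\sigma_i(u,c)$ says that $c$ is the sum of the outputs of the vertices below~$u$. Let $\theta_k$ be the conjunction of the axioms and $\sigma_k(\mathrm{root},0)$. It is false under every order in a structure which is not a $k$--system. In a $k$--system it is independent of the order by Lemma~\ref{sum}.
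\end{proof}

The models depend on integers $n\geq2$, $r\geq1$ and $b\geq1$. Put
$$q=2^b,\qquad \tau=q/2\in\Z/q,\qquad X=\F_2^{\,r}.$$
Take the cubical grid with vertex set $V=[n]^3$, where $[n]=\{1,\dots,n\}$. Let $E$ be its set of edges and $F$ its set of unit squares, the faces. Orient these arbitrarily, and write $\partial$ for the two boundary maps, so that $\partial\partial=0$. A {\em chain\/} is a function $h\colon E\to\Z/q$; it is a {\em cycle\/} if $\partial h=0$. Let $F(e)$ be the set of faces containing the edge~$e$.

Given $t\colon V\to\Z/q$, we define a $k$--system $\A_t$ on this grid. The numbers are the elements of $\Z/q$. The values of a face $f$ are the pairs $(f,\xi)$ with $\xi\in X$. The values of an edge $e$ are the triples
$$(e,\xi,c),\qquad \xi\in X^{F(e)},\quad c\in\Z/q,$$
and such a triple lies over $(f,\xi_f)$ for $f\in F(e)$. If a local state on $\{v\}$ chooses the values $(e,\xi_e,c_e)$, the output of $v$ is
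\begin{equation}\label{output}
t(v)+\sum_{e\ni v}(\partial e)(v)\,c_e .
\end{equation}
The relation $\Out$ holds only in the cases required by this and~(S4). Finally, we add any fixed tree of height $k$ with $V$ as its lowest level, and one table for each function from the children of a node to~$\Z/q$.

An edge contributes to (\ref{output}) with opposite signs at its two ends. So (S5) holds, and the sum of all outputs is $\sum_v t(v)$. Write $\delta_j$ for the characteristic function of the diagonal vertex $(j,j,j)$, and put
$$\A=\A_0,\qquad \A'=\A_{\tau\delta_1}.$$
These structures have the same atoms. The sentence $\theta_k$ is true in $\A$ and false in~$\A'$. If each node has at most $\rho$ children, the number of atoms satisfies
\begin{equation}\label{size}
N\leq 7n^3+3n^32^r+3n^3q\,2^{4r}+q+kn^3(1+q^\rho).
\end{equation}

We shall use three kinds of permutations of the atoms. Each moves only values.
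\begin{itemize}
\item A {\em translation\/} $u\in X^F$ adds $u_f$ to every coordinate $\xi_f$, in the values of faces and of edges.
\item A {\em gauge transformation\/} is a family $\lambda$ of functions $\lambda_f\colon X\to\Z/q$, $f\in F$. It sends $(e,\xi,c)$ to $\bigl(e,\xi,c+\sum_{f\in F(e)}(\partial f)(e)\lambda_f(\xi_f)\bigr)$.
\item A chain $h$ sends $(e,\xi,c)$ to $(e,\xi,c+h(e))$. We write $h\cdot x$ for its action on objects.
\end{itemize}
Translations and cycles are automorphisms of $\A$ and of $\A'$. So are gauge transformations, because $\partial\partial=0$. Conjugation by a translation $u$ replaces each $\lambda_f$ by its translate by~$u_f$. The cycle $\partial f$ acts as the gauge transformation which is constantly $1$ at $f$ and $0$ at the other faces.

\section{Proof of the theorem}
\label{proof}

Both parts of Theorem~\ref{main} will follow from the next statement.

\begin{proposition}\label{same}
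For each $n$ there is a number $a(n)$ with the following property. Let $\Pi$ be a program with $\ell$ variables which halts on $\A$ with at most $2^m$ active objects, where $m\geq1$. Put $s=2m/r$, and assume that
\begin{equation}\label{hyp}
b(1+\log_2m)\leq r/2,\qquad (\ell+2)s<n .
\end{equation}
Assume also that $\Pi$ has no operators, or that $b>a(n)$. Then $\Pi$ halts on $\A'$ with the same output as on~$\A$.
\end{proposition}

Here we suppose, as we may, that no variable is bound twice. We first show that active objects depend on few planes of the grid (Lemma~\ref{support}). We then transport all such objects from $\A$ to $\A'$ (Lemma~\ref{transport}). Lemma~\ref{weights} deals with the operators.

A {\em $j$--plane\/} is one of the three two-dimensional subgrids obtained by setting one coordinate equal to~$j$. For $S\subsetneq[n]$, let $G_S$ be the union of the $j$--planes with $j\notin S$. Let $C_S$ be the group of chains supported on the edges of these planes. Let $K_S\subset C_S$ be spanned by the boundaries of their faces, and put $K=K_\emptyset$. These groups decrease as $S$ grows, and
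\begin{equation}\label{join}
K_S+K_T=K_{S\cap T}.
\end{equation}
The {\em support\/} of an object $x$ is
$$S(x)=\{j\mid (\partial f)\cdot x\neq x\mbox{ for some face $f$ in a $j$--plane}\}.$$
Thus $K_S$ fixes $x$ iff $S(x)\subset S$. Since $K$ is abelian, $S(\kappa\cdot x)=S(x)$ for $\kappa\in K$. Call $x$ {\em small\/} if it, and every member of its transitive closure, has a support of size at most~$s$.

\begin{lemma}\label{support}
Under the hypotheses of Proposition~\ref{same}, every active object of the run on $\A$ is small.
\end{lemma}

\begin{proof}
The active objects form a transitive set, so it suffices to bound $|S(x)|$ for active~$x$. By Lemma~\ref{active}, the orbit of $x$ under $\mathrm{Aut}(\A)$ has size at most~$2^m$. So the translations fixing $x$ form a subspace $H\subset X^F$ of codimension at most~$m$. Call a face $f$ {\em good\/} if the projection of $H$ to the factor at $f$ has dimension at least~$r/2$. At most $2m/r=s$ faces are not good, and each face lies in just one plane. It is therefore enough to show that $\partial f$ fixes $x$ when $f$ is good.

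Let $\Lambda$ be the abelian group of gauge transformations, and $\Lambda_x$ the stabilizer of~$x$. The group $H$ acts on $Q=\Lambda/\Lambda_x$ by conjugation, and $|Q|\leq2^m$. Put $w=1+\lfloor\log_2m\rfloor$. By (\ref{hyp}), we can choose a subspace
$$Y=Y_1\oplus\dots\oplus Y_b\subset H,\qquad \dim Y_i=w,$$
which projects injectively to the factor at~$f$. Let $\nu_i$ be the sum of the elements of $Y_i$, taken in the group ring.

The ring $\F_2[Y_i]$ is isomorphic to $\F_2[z_1,\dots,z_w]/(z_1^2,\dots,z_w^2)$, with $\nu_i$ corresponding to $z_1\cdots z_w$. So every non-zero ideal contains~$\nu_i$. An element of $Q/2Q$ not killed by $\nu_i$ would thus generate a free submodule, of dimension $2^w>m$. This is impossible, so $\nu_iQ\subset2Q$. Hence $\nu=\nu_1\cdots\nu_b$ maps $Q$ into $2^bQ=0$.

Now let $\lambda$ vanish outside $f$, and let $\lambda_f$ be the characteristic function of a set of coset representatives for the image of $Y$ in~$X$. Since $\nu$ is the sum of all elements of $Y$, the transformation $\nu\lambda$ is constantly $1$ at $f$ and $0$ elsewhere. It lies in $\Lambda_x$, so $\partial f$ fixes~$x$.
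\end{proof}

The next two lemmas hold for chains with coefficients in any commutative ring, and for any non-zero element $\tau$ of that ring.

\begin{lemma}\label{grid}
For $S\subsetneq[n]$, the graph $G_S$ is connected, and every cycle in $C_S$ lies in~$K_S$.
\end{lemma}

\begin{proof}
Fix $j\notin S$, and list the planes of $G_S$ beginning with the three $j$--planes. Each plane after the first meets the union of its predecessors in a non-empty connected graph. Indeed, the second meets it in a line, and every later one in a union of lines containing lines of both directions. So $G_S$ is connected.

If two graphs have a non-empty connected intersection, each cycle in their union is a sum of a cycle in each. (Split it into two chains, and correct their boundaries by a chain in the intersection.) By induction, a cycle in $C_S$ is a sum of cycles in single planes, and these are sums of boundaries of faces.
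\end{proof}

\begin{definition}
A {\em position\/} is a chain $h$ with $\partial h=\tau(\delta_j-\delta_1)$ for some $j\in[n]$, called its {\em defect}. It {\em avoids\/} $S$ if $j\notin S$. We write $g\equiv_Sh$ if $g-h\in C_S$.
\end{definition}

For instance, $0$ is a position with defect~$1$. Over $\Z/q$ we have $2\tau=0$, so $-h$ is a position with the same defect as~$h$. By (\ref{output}), a position with defect $j$ acts as an isomorphism $\A\to\A'$, except for the relation $\Out$ at the vertex $(j,j,j)$.

\begin{lemma}\label{moves}
Let $S\subset T\subsetneq[n]$.
\begin{enumerate}
\item If the position $h$ avoids $S$, then some position $g\equiv_Sh$ avoids~$T$.
\item If the positions $g\equiv_Sh$ both avoid $T$, then $g\equiv_Th+\kappa$ for some $\kappa\in K_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), add to $h$ the chain $\tau$ times a path in $G_S$ from its defect vertex to a vertex $(j,j,j)$ with $j\notin T$. For (ii), a path in $G_T$ between the two defect vertices gives a chain $c\in C_T$ with $\partial c=\partial(g-h)$. Then $\kappa=g-h-c$ is a cycle in $C_S$, and Lemma~\ref{grid} applies.
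\end{proof}

Return to coefficients in $\Z/q$, and assume (\ref{hyp}); in particular $2s<n$. For a position $h$ avoiding $S$ and a small object $y$, put
$$P(h,S,y)=\{\mbox{positions }g\mid g\equiv_Sh\mbox{ and $g$ avoids }S\cup S(y)\}.$$
By Lemma~\ref{moves}(i), this set is non-empty if $|S|+s<n$. For small $x$ and $h$ avoiding $S(x)$, define the {\em transport\/} $h*x$ by recursion. If $x$ is an atom, $h*x=h\cdot x$. If $x$ is a set,
$$h*x=\{g*y\mid y\in x,\ g\in P(h,S(x),y)\}.$$
So the defect is moved out of the way of each element of $x$, along routes which $x$ does not notice. Clearly $h*x=x$ when $x$ is pure.

\begin{lemma}\label{transport}
Let $x$ be small, and let $h$ avoid $S(x)$.
\begin{enumerate}
\item If $g$ avoids $S(x)$ and $g\equiv_{S(x)}h$, then $g*x=h*x$.
\item For $\kappa\in K$, we have $(h+\kappa)*x=h*(\kappa\cdot x)=\kappa\cdot(h*x)$.
\item If $x$ is a set, $S\supset S(x)$, $|S|+s<n$, and $h$ avoids $S$, then
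$$h*x=\{g*y\mid y\in x,\ g\in P(h,S,y)\}.$$
\item The object $h*x$ is small, $S(h*x)=S(x)$, and $(-h)*(h*x)=x$.
\item In the situation of (iii), let $O\subset x$ be the $K_S$--orbit of $y$, and let $g\in P(h,S,y)$. Then transport by $g$ is a bijection from $O$ onto a $K_S$--orbit $O'$ which does not depend on~$g$. The orbits $O'$ partition $h*x$, and $|h*x|=|x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For sets this is clear from the definition. Among atoms, only a value $x$ of an edge $e$ needs attention. If $e$ lies in a $j$--plane, it borders a face of that plane, and the boundary of this face moves~$x$. So $j\in S(x)$. Hence $e$ is not an edge of $G_{S(x)}$, and $g(e)=h(e)$.

(ii) This is clear for atoms. For sets it follows by induction, since $K$ preserves supports and $P(h+\kappa,S,y)=P(h,S,y)+\kappa$.

(iii) The inclusion $\supset$ holds because $C_S\subset C_{S(x)}$. Conversely, let $y\in x$ and $g\in P(h,S(x),y)$. Choose $g'\in P(h,S,y)$. By Lemma~\ref{moves}(ii), there is a $\kappa\in K_{S(x)}$ with $g\equiv_{S(x)\cup S(y)}g'+\kappa$. Then $g*y=g'*(\kappa\cdot y)$ by (i) and~(ii), and $\kappa\cdot y\in x$.

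(iv) By (ii), $S(h*x)\subset S(x)$, so $h*x$ is small by induction. The identity is clear for atoms. Let $x$ be a set, and put $S=S(x)$. By (iii) and the induction hypothesis, the elements of $(-h)*(h*x)$ are the objects $(-g')*(g*y)$ with $y\in x$ and $g,g'\in P(h,S,y)$. Lemma~\ref{moves}(ii) gives $g'\equiv_{S\cup S(y)}g+\kappa$ with $\kappa\in K_S$, so this object is $(-\kappa)\cdot y\in x$. Taking $g'=g$ yields $y$ itself. This proves the identity, and $S(x)\subset S(h*x)$ follows from it.

(v) Transport by $g$ is $K_S$--equivariant by (ii) and injective by~(iv). By Lemma~\ref{moves}(ii), another choice of $g$ changes it by an element of~$K_S$. So, by (iii), $h*x$ is the union of the orbits $O'$, and $|h*x|\leq|x|$. The reverse inequality follows from~(iv). Hence different orbits $O$ have disjoint images.
\end{proof}

For the operators we need a single linear map which serves for all orbits at once. It will be a weighted sum of transports. The weights come from the following form of the Chinese remainder theorem. An $\F_p$--algebra is {\em perfect\/} if $z\mapsto z^p$ is bijective on it.

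\begin{lemma}\label{crt}
Let $I_1,\dots,I_l$ be ideals of a perfect commutative $\F_p$--algebra $R$, with reduced quotients. Suppose that $\mu_1,\dots,\mu_l\in R$ satisfy $\mu_i-\mu_j\in I_i+I_j$ for all $i,j$. Then there is a $\mu\in R$ with $\mu-\mu_i\in I_i$ for all~$i$.
\end{lemma}

\begin{proof}
The ideals $I_i$ are closed under $p$--th roots. So are their sums, since taking $p$--th roots is additive. Suppose, by induction, that $\mu$ works for all $i<l$. Then $\mu-\mu_l$ lies in each $I_i+I_l$, and so does its $p^l$--th root. Hence
$$\mu-\mu_l\in\prod_{i<l}(I_i+I_l)\subset\Bigl(\bigcap_{i<l}I_i\Bigr)+I_l .$$
Subtract from $\mu$ the component in the first summand.
\end{proof}

Fix $S\subsetneq[n]$ and a position $h$ avoiding~$S$. For $S\subset T\subsetneq[n]$, let $P_T$ be the set of $\equiv_T$--classes of positions $g\equiv_Sh$ which avoid~$T$. By Lemmas \ref{grid} and~\ref{moves}, $P_T$ is non-empty and $K_S/K_T$ acts simply transitively on it. So the space $\F_p[P_T]$ of formal linear combinations is a free module of rank one over the group algebra $\F_p[K_S/K_T]$. For $S\subset U\subset T$, the natural map $P_T\to P_U$ induces a map $\F_p[P_T]\to\F_p[P_U]$. Call a family of elements $\mu_T\in\F_p[P_T]$ {\em compatible\/} if these maps send $\mu_T$ to~$\mu_U$.

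\begin{lemma}\label{weights}
There is a number $a(n)$ such that the following holds when $b>a(n)$. For all $S$ and $h$ as above, and every prime $p$, there is a compatible family in which each $\mu_T$ generates the module $\F_p[P_T]$.
\end{lemma}

\begin{proof}
First consider chains over any coefficient ring in which $p$ is invertible. We construct a compatible family by induction on $|T|$. The set $P_S$ is a single point, and we give it weight~$1$.

Let $T\neq S$. A base point in $P_T$ identifies each $P_U$, for $S\subset U\subset T$, with $K_S/K_U$. Multiplication by $p$ is bijective on these groups, so their group algebras over $\F_p$ are perfect, and in particular reduced. Let $I_U$ be the kernel of the map from $R=\F_p[K_S/K_T]$ to $\F_p[K_S/K_U]$. By (\ref{join}), $I_U+I_{U'}=I_{U\cap U'}$. Thus the elements $\mu_U$ with $U\subsetneq T$ are pairwise congruent as in Lemma~\ref{crt}. That lemma provides a common lift~$\mu_T$.

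If $p$ is odd, apply this to $\Z/q$. The algebra $R$ is then a finite product of fields. By induction each $\mu_U$ is a unit, so $\mu_T$ is non-zero in every factor which survives in some $R/I_U$. Replace it by $1$ in the other factors. It is still a common lift, and it is now a unit, that is, a generator.

If $p=2$, apply the construction instead to the ring $\Z[1/2]$, with $1$ in place of~$\tau$. Do this for each $S$ and each $j\notin S$, starting from some position $h_j$ with defect~$j$. Write the resulting elements as formal sums of positions~$g$. Altogether only finitely many chains $g-h_j$ appear, and they depend only on~$n$. Choose $a(n)$ so that multiplication by $2^{a(n)}$ makes all of them integral.

Now let $b>a(n)$, and let $h$ be a position over $\Z/q$ with defect $j\notin S$. Replace each $g$ in the formal sums by
$$h+2^{b-1}(g-h_j)\pmod q .$$
This is a position over $\Z/q$ with the same defect as $g$, and it is $\equiv_S h$. The replacement preserves each relation~$\equiv_T$, so we obtain a compatible family over~$\Z/q$. Each $\mu_T$ has total weight $1$, since it maps to~$\mu_S$. Finally, $K_S/K_T$ is now a finite $2$--group, so $\F_2[K_S/K_T]$ is a local ring and its elements of total weight $1$ are units.
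\end{proof}

\begin{proof*}{Proof of Proposition~\ref{same}.}
Let $\bar x$ be an assignment which occurs at some subexpression in the run on~$\A$. Let $S$ be the union of the supports of its entries, so that $|S|\leq\ell s$ by Lemma~\ref{support}, and let $h$ avoid~$S$. The value of a term at $\bar x$ is small. Its support lies in $S$, because $K_S$ consists of automorphisms fixing~$\bar x$. We prove by induction on terms $t$ and formulas $\varphi$ that
\begin{equation}\label{claim}
t^{\A'}(h*\bar x)=h*t^{\A}(\bar x),\qquad
\A'\models\varphi(h*\bar x)\iff\A\models\varphi(\bar x).
\end{equation}
By (\ref{hyp}), $S$ together with two further supports is still a proper subset of $[n]$. Lemmas \ref{moves} and~\ref{transport} therefore apply at each step below. Note that transport sends atoms to atoms and sets to sets.

{\em Formulas.} Equations are preserved, since transport is injective. Relations hold of atoms only, and on atoms transport is the action of~$h$. This preserves all relations except $\Out$ at the defect vertex $(j,j,j)$. But a tuple satisfying $\Out$ at that vertex, in either structure, contains a value of an edge in a $j$--plane. Such a value has $j$ in its support, whereas $h$ avoids~$S$. Boolean combinations are clear.

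{\em Simple terms.} Variables and $\emptyset$ are clear. The transport of $\mathrm{Atoms}$ is a set of $N$ atoms, hence is $\mathrm{Atoms}$. If $y$ and $z$ have supports in $S$, then $h*\{y,z\}=\{h*y,h*z\}$ by Lemma~\ref{transport}(i) and~(iii). Together with the preservation of cardinalities, this settles $\mathrm{Pair}$, $\mathrm{Unique}$ and $\mathrm{Card}$.

{\em Union.} Let $x$ be the value of the argument; we may assume it is a set. By Lemma~\ref{transport}(iii), an element of $\bigcup(h*x)$ has the form $g'*z$, where $z\in y\in x$, $g\in P(h,S,y)$ and $g'\in P(g,S\cup S(y),z)$. Then $g'\in P(h,S,z)$, so this element lies in $h*\bigcup x$. Conversely, let $z\in y\in x$ and $g\in P(h,S,z)$. Choose $g'\equiv_{S\cup S(z)}g$ avoiding $S\cup S(z)\cup S(y)$. Then $g*z=g'*z\in g'*y\in h*x$.

{\em Comprehension.} Consider $\{t_1(y)\mid y\in t_2,\ \varphi(y)\}$, and let $x$ be the value of $t_2$ in~$\A$. The elements of $h*x$ are the $g*y$ with $y\in x$ and $g\in P(h,S,y)$. For these $g$ we have $g*\bar x=h*\bar x$. By induction, the value of the term in $\A'$ is therefore
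$$\{g*t_1^{\A}(\bar x,y)\mid y\in x,\ \A\models\varphi(\bar x,y),\ g\in P(h,S,y)\}.$$
The transport of its value in $\A$ is given by the same expression, with $P(h,S,z)$ in place of $P(h,S,y)$, where $z=t_1^{\A}(\bar x,y)$. Since $S(z)\subset S\cup S(y)$, we have $P(h,S,y)\subset P(h,S,z)$. Conversely, by Lemma~\ref{moves}(i), any $g\in P(h,S,z)$ is $\equiv_{S\cup S(z)}$ to a member of $P(h,S,y)$, and this does not change $g*z$. So the two sets are equal.

{\em Operators.} Transport is injective and fixes pure sets. So the three arguments are of the required kind in $\A$ iff they are in $\A'$, and then the prime $p$ and the number of matrices agree. Let $\Omega$ and $\Omega'=h*\Omega$ be the two index sets, and $M_i$ and $M_i'$ the matrices. Take the family $(\mu_T)$ of Lemma~\ref{weights} for $S$, $h$ and~$p$.

For a $K_S$--orbit $O\subset\Omega$, put $S_O=S\cup S(y)$, where $y\in O$. By Lemma~\ref{transport}(i) and~(v), each class $g\in P_{S_O}$ gives a bijection $O\to O'$, and so a linear map $B_O^g\colon\F_p^O\to\F_p^{O'}$. Put
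$$B_O=\sum_{g\in P_{S_O}}\mu_{S_O}(g)\,B_O^g .$$
Since $\mu_{S_O}$ is a generator, $B_O$ is one of the $B_O^g$ followed by the action of a unit of $\F_p[K_S/K_{S_O}]$. So it is invertible, and $B=\bigoplus_OB_O$ is an isomorphism $\F_p^\Omega\to\F_p^{\Omega'}$.

Let $O_1$ and $O_2$ be two orbits, and put $T=S_{O_1}\cup S_{O_2}$. For a position $g$ representing a class in $P_T$, the induction hypothesis gives $M_i'(g*y,g*z)=M_i(y,z)$ for $y\in O_1$ and $z\in O_2$. In terms of blocks,
$$B_{O_1}^g\,M_i[O_1,O_2]=M_i'[O_1',O_2']\,B_{O_2}^g .$$
Multiply by $\mu_T(g)$ and sum over $P_T$. By compatibility, the same identity results with $B_{O_1}$ and $B_{O_2}$ in place of $B_{O_1}^g$ and $B_{O_2}^g$. Thus $BM_i=M_i'B$ for all $i$, and the operator has the same value in both structures. This value is pure, which completes the proof of~(\ref{claim}).

The stages $x_i$ of the run on $\A$ have empty support. By (\ref{claim}) with $h=0$, the stages of the run on $\A'$ are their transports, and the formulas $\mathrm{halt}$ and $\mathrm{accept}$ have the same truth values in the two runs.
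\end{proof*}

\begin{proof*}{Proof of Theorem~\ref{main}.}
The sentences are those of Proposition~\ref{sentence}. Since $\theta_k$ is true in $\A$ and false in $\A'$, it suffices to meet the hypotheses of Proposition~\ref{same}.

(i) Let $\Pi$ have polynomial cost and $\ell$ variables. By Lemma~\ref{active}, there is an integer $c\geq1$ such that $\Pi$ has at most $N^c$ active objects on inputs of size $N\geq2$. Choose $n>10c(\ell+2)$, then $b>a(n)$, and take $k=1$ and $\rho=n^3$. For large $r$, (\ref{size}) gives $N\leq2^{5r}$. So we can take $m=5cr$, whence $s=10c$. Both inequalities in (\ref{hyp}) then hold for large~$r$.

(ii) Take $b=1$, $k=3d$ and $n=r^d$, and use the complete tree of height $3d$ with $\rho=r$ children at each node. Again $N\leq2^{5r}$ for large~$r$. For a program of cost $2^{O((\log N)^d)}$, we can take $m=O(r^d)$ by Lemma~\ref{active}. Then $s=O(r^{d-1})$, and (\ref{hyp}) holds for large~$r$.
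\end{proof*}

\begin{remark}
\begin{rm}
For these sentences the lower bound in (ii) is of the right kind. In a $k$--system with more than one number, every node has at most $\log_2N$ children, so there are at most $(\log_2N)^k$ vertices. A program can list all local states on the set of all vertices, and so decide $\theta_k$ at quasi-polynomial cost. We do not know whether every order invariant first order sentence can be evaluated at such a cost. Our result also leaves open whether some other logic captures polynomial time.
\end{rm}
\end{remark}

\end{document}
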